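# Roberts' rhombi are the only continuum of relative equilibria of the planar five-vortex problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the finiteness problem for five point vortices with arbitrary nonzero vorticities. The relative equilibria are finite in number unless the vorticities are proportional to a permutation of $(2,2,2,2,-1)$, and then all but finitely many of them are Roberts' rhombi. The collapse configurations with a given collapse constant are always finite in number. For every $N$, we also show that the vorticities admitting infinitely many relative equilibria lie in an algebraic set of codimension at least two.

## 1 Introduction

In Helmholtz's model [4], $N$ point vortices with positions $z_j\in\mathbb C$ and vorticities $\Gamma_j\in\mathbb R^*$ move according to
$$\dot z_j=\mathbf iV_j,\qquad V_j=\sum_{k\ne j}\frac{\Gamma_k}{\bar z_j-\bar z_k}.$$
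O'Neil [8] sorted the configurations that keep their shape into four classes. Equilibria and rigidly translating configurations have $V_1=\dots=V_N$. The others, called *central configurations*, satisfy $V_j=\Lambda(z_j-z_0)$ with $\Lambda\neq0$. They are *relative equilibria* if $\Lambda$ is real and *collapse configurations* otherwise. We count them modulo translations, rotations and dilations.

For four vortices, Hampton and Moeckel [3] proved finiteness of the relative equilibria under restrictions on the vorticities. Yu [12, 13] removed the restrictions and also treated collapse, using the method of Albouy and Kaloshin [1]. For five vortices there are two known obstacles to finiteness. Roberts [9] found a continuum of relative equilibria, with four vortices of vorticity $2$ at the vertices of an arbitrary rhombus and one of vorticity $-1$ at its center. Novikov and Sedov [7] found continua of collapse configurations along which $\Lambda$ varies.

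Yu and Zhu [14] proved that five vortices have at most 6 equilibria and at most 24 rigidly translating configurations. They obtained finiteness of the relative equilibria, and of the collapse configurations with fixed $\Lambda$, outside exceptional sets of vorticities of codimension two, and also for vorticities of one sign. For general $N$, Xue [11] recently proved finiteness of the relative equilibria outside a finite union of quadric hypersurfaces. In the Newtonian problem, the preprints [2, 5, 10] treat all positive masses for five bodies, and [6] treats generic masses for all $N$.

We determine the exceptional sets of [14] exactly.

**Theorem 1.1.** *Let $\Gamma_1,\dots,\Gamma_5$ be any nonzero real vorticities.*

1. *If they are not proportional to a permutation of $(2,2,2,2,-1)$, there are at most $5^8$ relative equilibria.*
2. *If they are, the relative equilibria are Roberts' rhombi and at most $5^8$ others.*
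3. *For each $\Lambda\in\mathbb C\setminus\mathbb R$ there are at most $5^8$ collapse configurations.*

The constant is a crude Bézout bound. The theorem follows from a classification in the complex domain. Put $\kappa=\Lambda/\bar\Lambda$, and let $\mathcal S_\kappa$ be the set of normalized complex central configurations, defined in Section 2.

**Theorem 1.2.** *For five nonzero real vorticities and $|\kappa|=1$, the set $\mathcal S_\kappa$ is infinite in exactly two cases, up to scaling and renumbering the vorticities:*
$$\kappa=1\ \text{ with }\ (2,2,2,2,-1),\qquad\qquad \kappa=-1\ \text{ with }\ (2,2,2,2,-3).$$
*In each case $\mathcal S_\kappa$ consists of a finite set and three curves of centered parallelograms. In the second case these curves contain no real configuration.*

The same method gives codimension two for any number of vortices. This improves the codimension one of [11].

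**Theorem 1.3.** *For every $N\geq2$ there is a closed algebraic set $\mathcal A_N\subset\mathbb C^N$ of codimension at least two such that $\mathcal S_1$ is finite for all nonzero vorticities outside $\mathcal A_N$. In particular, the real vorticities admitting infinitely many relative equilibria lie in a real algebraic set of dimension at most $N-2$.*

For $N\ge6$ we do not determine the exceptional set, nor whether it contains positive vorticities.

As in [1, 3, 11–14], we follow a complex curve of solutions to its singular points. The two-colored diagrams of [12, 14] record the terms of largest order there. We record instead the clusters at every scale; a grouping by orders of vanishing is also used in [6]. The main new tool is an identity valid at each scale separately (Rule IV). Its sum over all scales is the residue relation of [11]. It leaves only four patterns for five vortices, which we treat by expanding beyond the leading order, as is suggested in [13] and done for the Newtonian problem in [2]. No computer calculation is needed.

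Section 2 fixes notation and Section 3 proves the rules. Section 4 finds the four patterns, and Section 5 derives their vorticity constraints. The theorems are proved in Section 6.

## 2 Basic notations

For a set $J$ of indices, let
$$\Gamma_J=\sum_{j\in J}\Gamma_j,\qquad L_J=\sum_{j<k,\ j,k\in J}\Gamma_j\Gamma_k,\qquad L=L_{\{1,\dots,N\}}.$$
We abbreviate these as $\Gamma_{12}$, $L_{345}$, and so on. For real vorticities and nonempty $J$,
$$\Gamma_J^2-2L_J=\sum_{j\in J}\Gamma_j^2>0.\tag{2.1}$$
For coordinate vectors we write $z_{jk}=z_j-z_k$.

Given a central configuration, translate it so that $z_0=0$, and put $w=\bar\Lambda\bar z$. Then
$$w_j=\sum_{k\ne j}\frac{\Gamma_k}{z_{jk}},\qquad \kappa z_j=\sum_{k\ne j}\frac{\Gamma_k}{w_{jk}},\qquad 1\le j\le N.\tag{2.2}$$
We now regard $z,w\in\mathbb C^N$ as independent unknowns with all $z_{jk},w_{jk}\neq0$. The system is invariant under $(z,w)\mapsto(az,a^{-1}w)$. Let $\mathcal S_\kappa$ be the set of solutions with $z_{12}=1$. The classes of central configurations with $\Lambda/\bar\Lambda=\kappa$ inject into $\mathcal S_\kappa$, and we call their images *real*.

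We may multiply $w$ and all the vorticities by a common nonzero constant. There is also the *mirror symmetry* $(z,w,\kappa)\mapsto(w,\kappa z,\kappa^{-1})$.

For every vector $u$, system (2.2) gives
$$\sum_j\Gamma_ju_jw_j=\sum_{j<k}\Gamma_j\Gamma_k\frac{u_{jk}}{z_{jk}},\qquad \kappa\sum_j\Gamma_ju_jz_j=\sum_{j<k}\Gamma_j\Gamma_k\frac{u_{jk}}{w_{jk}}.\tag{2.3}$$
Hence $\sum\Gamma_jz_j=\sum\Gamma_jw_j=0$ and $\kappa L=L$.

Put $R_{jk}=z_{jk}w_{jk}$. Subtracting two equations of (2.2) gives
$$R_{jk}=\Gamma_{jk}-z_{jk}^2\sum_{l\ne j,k}\frac{\Gamma_l}{z_{jl}z_{kl}},\qquad \kappa R_{jk}=\Gamma_{jk}-w_{jk}^2\sum_{l\ne j,k}\frac{\Gamma_l}{w_{jl}w_{kl}}.\tag{2.4}$$

**Example 2.1.** Take the vorticities $(2,2,2,2,\gamma)$ and a centered parallelogram $z=(z_1,z_2,-z_2,-z_1,0)$. The first half of (2.2) gives $w=(w_1,w_2,-w_2,-w_1,0)$, where
$$w_1=\frac{\gamma+1}{z_1}+\frac{4z_1}{z_1^2-z_2^2},\qquad w_2=\frac{\gamma+1}{z_2}-\frac{4z_2}{z_1^2-z_2^2}.$$

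If $\gamma=-1$, applying this map twice returns $z$. We obtain a curve in $\mathcal S_1$. Its real points are those with $z_1/z_2\in\mathbf i\mathbb R$, which are Roberts' rhombi.

If $\gamma=-3$, then $z_1w_1=-z_2w_2=2(z_1^2+z_2^2)/(z_1^2-z_2^2)$, and applying the map twice returns $-z$. We obtain a curve in $\mathcal S_{-1}$. A real point would satisfy $|z_1|^2=-|z_2|^2$, so there is none.

In each case the three choices of diagonals give three curves.

## 3 Levels of a curve of central configurations and their rules

Every nonisolated point of $\mathcal S_\kappa$ lies on an irreducible algebraic curve $\mathcal C\subset\mathcal S_\kappa$. Fix such a curve. The coordinates are meromorphic functions on its smooth compact model $\widehat{\mathcal C}$. The following fact is standard; compare [11].

**Lemma 3.1.** *If $R_{jk},R_{jl},R_{kl}$ are constant on $\mathcal C$, so is $z_{jl}/z_{jk}$. At least one $R_{jk}$ is nonconstant.*

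*Proof.* The ratio $\rho=z_{jl}/z_{jk}$ satisfies $R_{jl}/\rho-R_{kl}/(\rho-1)=R_{jk}$, which is a nontrivial quadratic equation. If all $R_{jk}$ were constant, then all $z_{jk}$ would be constant because $z_{12}=1$. By (2.2), $w$ and $z$ would be constant too. ∎

A *level* is a pair $(p,m)$ with $p\in\widehat{\mathcal C}$ and $m\in\mathbb Z+\frac12$. When working at a level, we choose a local parameter $t$ at $p$ and replace $(z,w)$ by $(t^{-m}z,t^mw)$. All limits are taken as $t\to0$. No integral power of $t$ now occurs in the coordinates. Each linear combination of them is therefore *small* (it tends to $0$) or *large* (it tends to $\infty$).

We write $f\equiv f'$ if $f-f'\to0$. We write $f\prec f'$, $f\preceq f'$ and $f\sim f'$ if $f/f'$ tends to $0$, is bounded, and tends to $1$, respectively.

The relations $z_j\equiv z_k$ and $w_j\equiv w_k$ define partitions $P$ and $Q$ of the indices. Let $a_{jk}$ and $b_{jk}$ be the orders of $z_{jk}$ and $w_{jk}$ at $p$ before rescaling. Then $P$ joins $j,k$ exactly when $a_{jk}>m$, and $Q$ joins them exactly when $b_{jk}>-m$.

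Set $\chi_{jk}=1$ if both partitions separate $j,k$, set $\chi_{jk}=-1$ if both join them, and set $\chi_{jk}=0$ otherwise. With $L_P=\sum_{A\in P}L_A$, we have
$$L-L_P-L_Q=\sum_{j<k}\chi_{jk}\Gamma_j\Gamma_k.\tag{3.1}$$
A level is *proper* if $P$ and $Q$ each have at least two blocks.

The mirror symmetry exchanges $P$ and $Q$. We use the mirror versions of the following rules without further comment.

**Rule I.** *If $j\in A\in P$, then $w_j\equiv\sum_{k\in A\setminus\{j\}}\Gamma_k/z_{jk}$. Hence $\sum_{j\in A}\Gamma_jw_j\equiv0$, and $w_j$ is small if $A=\{j\}$.*

**Rule II.** *If $\{j,k\}\in P$, then $w_j\equiv\Gamma_k/z_{jk}$ and $w_k\equiv-\Gamma_j/z_{jk}$ are large. Moreover, $Q$ joins $j,k$ if and only if $\Gamma_{jk}=0$.*

**Rule III.** *If $A\in P$ is contained in a block of $Q$, then $L_A\le0$.*

**Rule IV.** *At every level,*
$$\kappa L_P+L_Q=L.$$
*In particular, if at most one block of $P$ has nonzero total vorticity, then $L_Q=0$.*

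**Rule V.** *The function $R_{jk}$ has a pole at $p$ if and only if $\chi_{jk}=1$ at some level over $p$. It has a zero at $p$ if and only if $\chi_{jk}=-1$ at some level over $p$. In particular, $\mathcal C$ has a proper level.*

**Rule VI.** *If $L=0$, the sum of $L_P$ over all levels is zero.*

*Proof.* Rule I follows from (2.2), because the omitted terms are small. Rule II is a special case.

For Rule III, if $\Gamma_A=0$, use (2.1). Otherwise Rule I shows that all $w_j$ with $j\in A$ are small. Fix $l\in A$, multiply the congruences of Rule I by $\Gamma_jz_{jl}$, and add. This gives $L_A=0$.

For Rule IV, apply (2.3) to two different points of the curve, before rescaling. For a constant $\tau\in\mathbb C^*$,
$$\kappa\sum_{j<k}\Gamma_j\Gamma_k\frac{z_{jk}(\tau t)}{z_{jk}(t)}=\kappa\sum_j\Gamma_jz_j(\tau t)w_j(t)=\sum_{j<k}\Gamma_j\Gamma_k\frac{w_{jk}(t)}{w_{jk}(\tau t)}.$$
Letting $t\to0$ gives an identity of Laurent polynomials,
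$$\kappa\sum_{j<k}\Gamma_j\Gamma_k\tau^{a_{jk}}=\sum_{j<k}\Gamma_j\Gamma_k\tau^{-b_{jk}}.$$
Adding the coefficients of the powers with exponent greater than $m$ gives $\kappa L_P=L-L_Q$. In the particular case stated, $L_P=L$, so $L_Q=L-\kappa L=0$.

Rule V holds because $\chi_{jk}=1$ means $a_{jk}<m<-b_{jk}$, while $\chi_{jk}=-1$ means $-b_{jk}<m<a_{jk}$. Some $R_{jk}$ has a pole by Lemma 3.1.

Finally, if $L=0$, the sum of $L_P$ over the levels at $p$ is $\sum_{j<k}\Gamma_j\Gamma_ka_{jk}$. The orders of a meromorphic function add up to zero over $\widehat{\mathcal C}$, which gives Rule VI. ∎

In this section, only Rule III uses that the vorticities are real.

## 4 Construction of the five-vortex levels

In Sections 4 and 5 we take $N=5$ and real vorticities. Blocks are separated by vertical bars.

**Proposition 4.1.** *Up to renumbering and mirror symmetry, every proper level is of one of the following types.*

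| Type | $P$ | $Q$ |
|---|---|---|
| Ia | $12\mid3\mid4\mid5$ | $1\mid2\mid345$ |
| Ib | $123\mid4\mid5$ | $1\mid2\mid345$ |
| II | $12\mid34\mid5$ | $13\mid24\mid5$ |
| III | $123\mid45$ | $124\mid35$ |

*Proof.* If one partition consists of singletons, Rule I shows that the other has a single block. The possible block sizes are therefore $2111,\ 221,\ 311,\ 32,\ 41$. By mirror symmetry, assume that $Q$ comes no earlier than $P$ in this list.

*Case 1: $P=12|3|4|5$.* Here $w_3,w_4,w_5$ are small and $w_1,w_2$ are large. So the level is of type Ia, or $Q=12|345$. In the latter case $\Gamma_{12}=0$, and Rule IV gives $L_P=\Gamma_1\Gamma_2=0$, which is false.

*Case 2: $P=12|34|5$.* Only $w_5$ is small, so $\{5\}\in Q$ and $z_5$ is small. Another singleton $\{j\}\in Q$ would give $z_j\equiv z_5$, so there is none. If $Q=1234|5$ or $Q=P$, then $\Gamma_{12}=\Gamma_{34}=0$ and $L_Q=L_{12}+L_{34}<0$, contrary to Rule IV. This leaves type II.

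*Case 3: $P=123|4|5$.* The indices with $w_j$ small form a block $B$ of $Q$ containing $4$ and $5$. If $B$ contained two of $1,2,3$, it would contain the third by Rule I, and the level would not be proper.

If $B=45$, then $Q=123|45$ and $w_1$ is large, so $\Gamma_{123}=0$. Rule IV gives $L_{123}=0$, contrary to (2.1).

If $B=345$, the level is of type Ib, or $Q=12|345$. In the latter case $\Gamma_{12}=0$, and Rule IV gives $0=L_{123}=\Gamma_1\Gamma_2$, which is false.

*Case 4: $P=123|45$.* Suppose first that $Q$ separates $4$ and $5$. Then the level is of type III, or $Q=1234|5$. In the latter case $z_4\equiv z_5\equiv0$ and $z_1$ is large, so $\Gamma_{123}=0$ by Rule I. Then $L_Q=L_{123}<0$, contrary to Rule IV.

Suppose next that $Q$ joins $4$ and $5$. Then $\Gamma_{45}=0$, and so $L_Q=0$. For $Q=123|45$ and $Q=12|345$, Rule III and $L_{345}=L_{45}<0$ give $L_Q<0$.

There remains $Q=1245|3$. Now $z_1,z_2,z_3$ are small and $z_4\equiv z_5$ is large. By (2.4), $w_{45}\preceq z_{45}/z_4^2$. Let $J=\{j:w_{j4}\preceq w_{45}\}$, so that $\{4,5\}\subset J\subset\{1,2,4,5\}$. From (2.2),
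$$\kappa\sum_{j\in J}\Gamma_jz_jw_{j4}=L_J+\sum_{j\in J,\ k\notin J}\Gamma_j\Gamma_k\frac{w_{j4}}{w_{jk}}.$$
Both sums tend to zero, so $L_J=0$. Since $L_{45}=L_{145}=L_{245}\ne0$, we get $J=\{1,2,4,5\}$. The right side is then $\prec w_{45}$. The left side is $\sim\kappa\Gamma_5z_5w_{54}$ with $z_5$ large. This is a contradiction.

*Case 5: $P=1234|5$.* Here $w_5$ is small. If $Q=1235|4$, Rule I makes $w_4$ small as well, which is impossible. If $Q=P$, then $w_1$ is large and $\Gamma_{1234}=0$. Thus $L_Q<0$, contrary to Rule IV. ∎

## 5 The vorticity constraints

### 5.1 Constraints of leading order

For types II and III, let $A,A'$ be the first two blocks of $P$ in the table, and $B,B'$ the first two blocks of $Q$. By Rule I, the matrix of total vorticities of their intersections is singular; compare Diagrams 18 and 19 of [14]. Its entries are nonzero. By Rule II, its second row and its second column have nonzero sums. Since it has rank one, the sum of all its entries is nonzero. We scale the vorticities so that this sum is $1$. Then
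$$\begin{pmatrix}\Gamma_{A\cap B}&\Gamma_{A\cap B'}\\ \Gamma_{A'\cap B}&\Gamma_{A'\cap B'}\end{pmatrix}=\begin{pmatrix}gh&gh'\\ g'h&g'h'\end{pmatrix},\qquad g+g'=h+h'=1.$$
Put $G=gg'$ and $H=hh'$. Both are nonzero and at most $\frac14$. Direct computation gives
$$\begin{array}{llll}
\text{II:}&L_P=(1-2G)H,&L_Q=(1-2H)G,&L-L_P-L_Q=2GH+\Gamma_5,\\[2pt]
\text{III:}&L_P=L_{12}+(1-2G)H,&L_Q=L_{12}+(1-2H)G,&L-L_P-L_Q=2GH-L_{12}.
\end{array}\tag{5.1}$$

**Proposition 5.1.**

1. *Let $\kappa=1$. Then type Ib does not occur. Type Ia requires $\Gamma_{345}=0$, type II requires $\Gamma_5=-2GH$, and type III requires $L_{12}=2GH$.*
2. *If $\kappa\neq1$ and a proper level exists, then $\kappa=-1$. In types Ia and Ib, $L_P=L_Q<0$. In type II, $G=H$, $\Gamma_5=-2G(1-G)$ and $L_P=G(1-2G)$. In type III, $G=H$, $L_{12}=-2G(1-G)$ and $L_P=-G$.*

*Proof.* Put $(J,c)=(345,0)$ in type Ia and $(J,c)=(45,\Gamma_3)$ in type Ib. Then
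$$L_P=L_{12}+c\Gamma_{12},\qquad L_Q=L_J+c\Gamma_J,\qquad L-L_P-L_Q=\Gamma_{12}\Gamma_J.$$
In both types $\Gamma_1w_1+\Gamma_2w_2\equiv0$ and $w_1\not\equiv w_2$, so $\Gamma_{12}\ne0$. In type Ib, likewise, $\Gamma_{45}\neq0$. Part 1 now follows from Rule IV and (5.1).

Let $\kappa\ne1$. Then $L=0$. Rule IV gives $L_P=L_Q$, and both vanish unless $\kappa=-1$. In types Ia and Ib we get $2L_P=-\Gamma_{12}\Gamma_J$. By (2.1),
$$0<\Gamma_{12}^2-2L_{12}=\Gamma_{12}(\Gamma_{12}+\Gamma_J+2c),\qquad 0<\Gamma_J^2-2L_J=\Gamma_J(\Gamma_{12}+\Gamma_J+2c).$$
Hence $\Gamma_{12}\Gamma_J>0$ and $L_P<0$. The formulas for types II and III follow from (5.1). In every type $L_P\ne0$, so $\kappa=-1$. ∎

From now on $\kappa=\pm1$. In types II and III we use the following coordinates. Let $D$ be the $z$-center of vorticity of $A$ minus that of $A'$. Let $E$ be the $w$-center of vorticity of $B$ minus that of $B'$. Both are large, and we put $\epsilon=1/(DE)$. Set $Z_j=g'$ on $A$, $Z_j=-g$ on $A'$, $W_j=h'$ on $B$, and $W_j=-h$ on $B'$. For $j\in A\cup A'$ write
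$$z_j=z_*+DZ_j+\frac{x_j}E,\qquad w_j=w_*+EW_j+\frac{\kappa y_j}D,\tag{5.2}$$
where $(z_*,w_*)=-\Gamma_5(z_5,w_5)$ in type II and $(z_*,w_*)=0$ in type III.

The $\Gamma$-weighted sums of $x$ and of $W$ vanish over $A$ and over $A'$. Those of $y$ and of $Z$ vanish over $B$ and over $B'$. The quantities $z_*,w_*,x_j/E,y_j/D$ are small. Rule I therefore gives
$$\sum_k\frac{\Gamma_k}{x_{jk}}\to W_j,\qquad \sum_k\frac{\Gamma_k}{y_{jk}}\to Z_j,\tag{5.3}$$
where $k\neq j$ runs over the block of $j$ in $P$ and in $Q$, respectively.

### 5.2 Type II

**Proposition 5.2.** *Suppose that $\mathcal C$ has a level of type II, with either $\kappa=1$, or $\kappa=-1$ and $G>0$. Then the vorticities are proportional to $(2,2,2,2,-1)$ or $(2,2,2,2,-3)$, respectively, and $\mathcal C$ is a curve of Example 2.1.*

*Proof.* Put $\gamma=\Gamma_5$ and $n=1+\gamma$, and introduce
$$X=(a,a',b,b',\zeta,\omega)=(x_{12},\,x_{34},\,y_{13},\,y_{24},\,\kappa Ez_5,\,Dw_5).$$
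Thus $x=(h'a,-ha,h'a',-ha')$ and $y=(g'b,g'b',-gb,-gb')$. By (5.3) and the equations of the fifth vortex,
$$X\to X_0=(g,g',h,h',\zeta_0,\omega_0),\qquad \zeta_0=\frac{h'-h}H,\quad\omega_0=\frac{g'-g}G.$$

Solutions of (2.2) are critical points of the locally defined function
$$\Phi=\sum_{j<k}\Gamma_j\Gamma_k(\log z_{jk}+\kappa\log w_{jk})-\sum_j\Gamma_jz_jw_j.$$
Restrict $\Phi$ to $\sum\Gamma_jz_j=\sum\Gamma_jw_j=0$, where $(D,E,X)$ are coordinates. We have
$$\sum_j\Gamma_jz_jw_j=H(ga+g'a')+\kappa G(hb+h'b')+\kappa\epsilon\big[\gamma n\zeta\omega+GH(a-a')(b-b')\big].$$
The large differences are
$$z_{jk}=D(1+\epsilon x_{jk})\quad(j\in A,\ k\in A'),\qquad z_{j5}=D\big(Z_j+\epsilon(x_j-\kappa n\zeta)\big),$$
$$w_{jk}=E(1+\kappa\epsilon y_{jk})\quad(j\in B,\ k\in B'),\qquad w_{j5}=E\big(W_j+\epsilon(\kappa y_j-n\omega)\big).$$
The coefficients of $\log D$ and $\log E$ in $\Phi$ vanish by Rule IV. Up to an additive constant, $\Phi$ is therefore a holomorphic function of $(X,\epsilon)$ near $(X_0,0)$. It has the expansion $\Phi_0+\kappa\epsilon\Phi_1+\epsilon^2\Phi_2+\cdots$, with
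$$\Phi_0=H(g^2\log a-ga+g'^2\log a'-g'a')+\kappa G(h^2\log b-hb+h'^2\log b'-h'b'),$$
$$\Phi_1=\gamma n(\zeta\omega_0+\zeta_0\omega-\zeta\omega)-GH(a-a')(b-b').$$

*First order.* All partial derivatives of $\Phi$ vanish along our branch of $\mathcal C$. The limit of $\partial_\epsilon\Phi=0$ is $\Phi_1(X_0)=0$, that is,
$$(g-g')(h-h')(\gamma n-G^2H^2)=0.\tag{5.4}$$

If $\kappa=-1$ and $0<G=H\le\frac14$, then $-1<\gamma<0$, so the last factor is negative. Thus $G=H=\frac14$ and $\gamma=-\frac38$.

If $\kappa=1$, the last factor is $GH(3GH-2)$. So $GH=\frac23$, or one of $G,H$ equals $\frac14$. In all these cases $n\ne0$.

Consider the six equations $\partial_X\Phi=0$, with those for $\zeta$ and $\omega$ divided by $\epsilon$. Since $\gamma n\neq0$, their Jacobian in $X$ is invertible at $(X_0,0)$. They have a unique local solution $X(\epsilon)$, and the branch follows it. As $\partial_\epsilon\Phi=0$ along the branch, $\Phi(X(\epsilon),\epsilon)$ is constant.

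*Second order, for $\kappa=1$.* The large $z$-differences contribute to $\Phi_2$ the quantity
$$-\frac12\Big[gHa^2\Big(g'+\frac\gamma{g'^2}\Big)+g'Ha'^2\Big(g+\frac\gamma{g^2}\Big)+\gamma n^2\zeta^2\,\frac{1-3G}{G^2}\Big].$$
The large $w$-differences contribute the mirror expression.

At $X_0$, the Hessian of $\Phi_0$ in $(a,a',b,b')$ is $-\operatorname{diag}(H,H,G,G)$, and $\partial_\zeta\Phi_1=\partial_\omega\Phi_1=0$. The coefficient of $\epsilon^2$ in $\Phi(X(\epsilon),\epsilon)$ is therefore
$$\Phi_2+\frac{(\partial_a\Phi_1)^2+(\partial_{a'}\Phi_1)^2}{2H}+\frac{(\partial_b\Phi_1)^2+(\partial_{b'}\Phi_1)^2}{2G},$$
evaluated at $X_0$. Use $\gamma=-2GH$, $(h-h')^2=1-4H$ and $g^5+g'^5=1-5G+5G^2$. The vanishing of this coefficient becomes $T(G,H)+T(H,G)=0$, where
$$T(G,H)=\frac{(1-2GH)^2(1-3G)(1-4H)}{GH}+\frac{H^2(1-5G+5G^2)}G-\frac{GH(1-2G)}2+G^2H(1-4H).$$

If $GH=\frac23$, then $G,H<0$, and $u=G+H\le-2\sqrt{2/3}<-\frac32$. In that case
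$$GH\,\big[T(G,H)+T(H,G)\big]=u^3-\tfrac{10}3u^2+\tfrac13u+\tfrac{98}{27}<0,$$
a contradiction. So, by symmetry, we may assume $G=\frac14$. Then
$$T(\tfrac14,H)+T(H,\tfrac14)=\frac{(1-4H)(17-17H+3H^2)}{16H}.$$
The quadratic factor is positive for $H\le\frac14$. Hence $H=\frac14$ and $\gamma=-\frac18$.

*The curve.* For both signs of $\kappa$ we have found $\Gamma_1=\dots=\Gamma_4=\frac14$, and the vorticities are as asserted. Apply the substitution $z\mapsto-(z_4,z_3,z_2,z_1,z_5)$, and the same substitution to $w$. It preserves $D$, $E$, $X_0$ and the equations. By uniqueness it fixes $X(\epsilon)$. Thus $z_4=-z_1$, $z_3=-z_2$ and $z_5=0$ along the branch, and hence on all of $\mathcal C$. ∎

### 5.3 Type III

**Proposition 5.3.** *Suppose that $\mathcal C$ has a level of type III. If $\kappa=-1$, then $G>0$. If $\kappa=1$, the vorticities are proportional to*
$$\big(64,\ 64,\ -47\pm\sqrt{161},\ -47\mp\sqrt{161},\ 16\big).\tag{5.5}$$

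*Proof.* Put $s=\Gamma_{12}=gh$ and $\delta=\Gamma_2-\Gamma_1$, so that $\delta^2=s^2-4L_{12}$. Since $R_{12}\to0$, formulas (2.4) and (5.3) give
$$\frac{\Gamma_3x_{12}^2}{x_{13}x_{23}}\to s,\qquad \frac{\Gamma_1}{x_{13}}+\frac{\Gamma_2}{x_{23}}\to h,\qquad x_{45}\to g'.\tag{5.6}$$
The first limit shows that $x_{12},x_{13},x_{23}$ have the same order. The second shows that they are bounded. So $x$ is bounded. Likewise $y$ is bounded, with $y_{35}\to h'$. Define
$$d=\lim x_{12},\quad d'=\lim y_{12},\quad \xi=\lim\frac{\Gamma_1x_{13}+\Gamma_2x_{23}}s,\quad\eta=\lim\frac{\Gamma_1y_{14}+\Gamma_2y_{24}}s.$$

Multiply (5.3) by $\Gamma_jx_j$ and sum over $A$, and do the same with $y$ and $B$. This gives
$$gH\xi=L_{123}=L_{12}+g^2H,\qquad hG\eta=L_{124}=L_{12}+h^2G.\tag{5.7}$$
Since $\Gamma_1x_{23}+\Gamma_2x_{13}\to s\xi+\delta d$, the limits (5.6) and their mirror images give
$$h'd^2=\delta d+s\xi,\qquad g'd'^2=\delta d'+s\eta.\tag{5.8}$$

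One more relation comes from the next order. By (2.3) with $u=x/E$,
$$\sum_{j\in B}\Gamma_jx_j+\kappa\epsilon\sum_j\Gamma_jx_jy_j=L_P+\sum_{j\in A,\,k\in A'}\Gamma_j\Gamma_k\frac{\epsilon x_{jk}}{1+\epsilon x_{jk}}=L_P+O(\epsilon^2).$$
By the second half of (2.2),
$$\sum_{j\in B}\Gamma_jx_j=E\sum_{j\in B}\Gamma_jz_j=\kappa\sum_{j\in B,\,k\in B'}\frac{\Gamma_j\Gamma_k}{1+\kappa\epsilon y_{jk}}=\kappa H+O(\epsilon^2).$$
Subtracting, we find $L_P=\kappa H$ and $\sum\Gamma_jx_jy_j\to0$. Written out, the latter says
$$GH(\xi-g')(\eta-h')+\frac{L_{12}}s\,dd'=0.\tag{5.9}$$

*Case $\kappa=1$.* Here $L_{12}=2GH$, so $\xi=1+g'$, $\eta=1+h'$ and $dd'=-s/2$. The second equation of (5.8) becomes $4(1+h')d^2-2\delta d=g's$. Combining it with the first gives
$$2(2+h')d^2=-s(2+g'),\qquad 2(2+h')\delta d=-s(4+4g'+4h'+3g'h').$$
Put $\nu=g'h'=\Gamma_5$, so that $g'+h'=1+\nu-s$ and $\delta^2=s(s-8\nu)$. Square the second equation, substitute the first, and divide by $s^2$:
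$$0=2(6+3\nu-2s)(s-8\nu)+(8+7\nu-4s)^2=\Big(\nu+8-\frac{13}4s\Big)^2+\frac{23}{16}\delta^2.$$
The vorticities are real, so both squares vanish. Hence $\delta=0$, $\nu=\frac8{25}$ and $s=\frac{64}{25}$. Together with $\Gamma_{34}=1-s-\nu$ and $\Gamma_3\Gamma_4=s\nu$, this gives (5.5).

*Case $\kappa=-1$.* Suppose that $G<0$. From $0\le\delta^2=s^2+8G(1-G)$ we get $s^2>G^2$, that is, $|h|>|g'|$. Since $G=H$, it follows that $h=g$ and $g'<0<g$. Now (5.7) and (5.9) give
$$\xi=\eta=-\frac{1+g'^2}g,\qquad dd'=\frac{G(1+g')^2}{2(1-G)}\le0.$$
By (5.8), $d$ and $d'$ are roots of the same real quadratic. The product of its roots is $g(1+g'^2)/g'<0$, so they are real and nonzero. As $dd'\le0$, the numbers $d,d'$ are the two different roots. Comparing the two products gives
$$2(1-G)(1+g'^2)=g'^2(1+g')^2.$$
This is impossible, because $1-G=1-g'+g'^2>g'^2$ and $2(1+g'^2)\ge(1+g')^2$. ∎

### 5.4 Type Ia

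**Proposition 5.4.** *Let $\kappa=1$, and suppose that $\mathcal C$ has a level of type Ia. Then:*

1. *$\Gamma_1=\Gamma_2$ and $\Gamma_{345}=0$;*
2. *one of $R_{34},R_{35},R_{45}$ is nonconstant;*
3. *the vorticities are not proportional to a permutation of $(2,2,2,-1,-1)$.*

*Proof.* In this proof $j,k$ range over $\{3,4,5\}$. We know that $\Gamma_{345}=0$ and $s=\Gamma_{12}\ne0$. By Rule I, $z_1,z_2$ and the $w_j$ are small, the $z_j$ are large, and
$$\sum_j\Gamma_jz_j=\Gamma_3z_{35}+\Gamma_4z_{45}\equiv0.\tag{5.10}$$
Hence all the $z_{jk}$ have the same order as $X=z_{43}$.

We also have $z_j\preceq X$. Otherwise there is another level over the same point at which $X$ is small and the $z_j$ are large. There $P=12|345$ and $Q$ has at least three blocks, contrary to Proposition 4.1.

Put $\mu=\sum_j\Gamma_jw_j=-\Gamma_1w_1-\Gamma_2w_2$. By (2.2),
$$w_j=\sum_{k\ne j}\frac{\Gamma_k}{z_{jk}}+\frac{s+o(1)}{z_j},\qquad \mu=\sum_j\Gamma_j\frac{s+o(1)}{z_j}.\tag{5.11}$$
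We claim that $\mu\neq0$, $1/z_j\preceq\mu$ and $w_j\preceq\mu$. If some $z_j\prec X$, this index is unique, its term dominates in $\mu$, and the claim follows. Otherwise the limits $\hat z_j=\lim z_j/X$ are distinct and nonzero, and $\sum\Gamma_j=\sum\Gamma_j\hat z_j=0$. The Vandermonde determinant then shows that $\sum\Gamma_j/\hat z_j\ne0$, and the claim follows again.

*Part 1.* Put $\epsilon=\mu z_{12}$, which tends to zero. By Rule II, $w_1\sim\Gamma_2/z_{12}$ and $w_2\sim-\Gamma_1/z_{12}$. Equate the two expressions (2.4) for $R_{12}$, and expand in $w_j/w_1$ and $w_j/w_2$, which are $O(\epsilon)$:
$$z_{12}^2\sum_j\frac{\Gamma_j}{z_{1j}z_{2j}}=\frac{w_{12}^2}{w_1w_2}\Big[\mu\Big(\frac1{w_1}+\frac1{w_2}\Big)+\Big(\frac1{w_1^2}+\frac1{w_1w_2}+\frac1{w_2^2}\Big)\sum_j\Gamma_jw_j^2+O(\epsilon^3)\Big].\tag{5.12}$$
The left side is $O(\epsilon^2)$. The factor before the bracket has a nonzero limit, and the bracket is $(\Gamma_2^{-1}-\Gamma_1^{-1})\epsilon+o(\epsilon)$. Hence $\Gamma_1=\Gamma_2$.

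*Part 2.* Suppose that the three functions are constant. Then $z_{35}/z_{45}$ is constant by Lemma 3.1, and the sum in (5.10) vanishes identically. But (2.2) gives
$$\sum_j\Gamma_jz_j=\Gamma_1\sum_j\Gamma_j\Big(\frac1{w_{j1}}+\frac1{w_{j2}}\Big)\sim-\frac{2\Gamma_1\mu}{w_1^2}\ne0.$$

*Part 3.* Suppose otherwise. By part 1, we may take the vorticities to be $(2,2,2,-1,-1)$ in this order, so $s=4$.

If $z_j\prec X$ for some $j$, then $w_j\sim s/z_j$ dominates the other two $w_k$. Rule I gives $z_j\sim-\Gamma_j/w_j$, so $s=-\Gamma_j$, which is false. Thus $(\hat z_3,\hat z_4,\hat z_5)=(c,c+1,c-1)$ with $c\ne0,\pm1$. By (5.11), the limits $\hat w_j=\lim Xw_j$ and $\hat\mu=\lim X\mu$ are
$$\hat w_3=\frac4c,\qquad\hat w_4=\frac32+\frac4{c+1},\qquad\hat w_5=-\frac32+\frac4{c-1},\qquad\hat\mu=-\frac8{c(c^2-1)}.$$

Rule I for $z_3$ gives $c\,\hat w_{34}\hat w_{35}+\hat w_{34}+\hat w_{35}=0$. With $r=c^2$, this is
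$$3r^2-19r+32=0.\tag{5.13}$$
Next, $w_1+w_2=-\mu/2$, so the terms of order $\epsilon^2$ in (5.12) give
$$\sum_j\frac{\Gamma_j}{\hat z_j^2}+\sum_j\Gamma_j\hat w_j^2+\frac{\hat\mu^2}2=0.$$
The first sum is $S=(2-6r)/\big(r(r-1)^2\big)$, and the second is $16S-\frac92+\frac{24}{r-1}$. Clearing denominators, we get
$$0=3r^3-22r^2+87r-44=(r-1)(3r^2-19r+32)+12(3r-1).$$
So $r=\frac13$, which does not satisfy (5.13). ∎

## 6 Proofs of the main results

**Proof of Theorem 1.2.** It suffices to show that every irreducible curve $\mathcal C\subset\mathcal S_\kappa$ is one of the curves of Example 2.1. By Rule V, $\mathcal C$ has a proper level.

*Part 1: $\kappa\ne1$.* Here $L=0$. By Proposition 5.1, $\kappa=-1$ and $L_P\neq0$ at every proper level. At all other levels $L_P=0$ by Rule IV. Rule VI therefore yields a proper level with $L_P>0$. By Propositions 5.1 and 5.3, it is of type II with $G>0$. Proposition 5.2 now applies.

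*Part 2: $\kappa=1$.* If a level of type II occurs, Proposition 5.2 applies. We assume that none occurs and derive a contradiction.

Suppose that a level of type III occurs. No three of the vorticities (5.5) add up to zero, so every proper level is of type III. Only one pair of these vorticities is equal, so $\chi_{12}=-1$ at every proper level. By Rule V, $R_{12}$ has a zero and no pole, which is impossible.

Hence every proper level is of type Ia. Call a pair of indices *active* if it plays the role of $\{1,2\}$ at such a level, mirror images included. By Rule V, $R_{jk}$ has a pole if and only if some active pair contains exactly one of $j,k$. By Proposition 5.4(2), there are at least two active pairs.

We next locate the zeros. Suppose that $R_{jk}$ vanishes at $p$. Then $\chi_{jk}=-1$ at some level over $p$. This does not happen in type Ia, so the level is not proper. Say that $Q$ has one block. Rule IV gives $L_P=0$, and Rule III then gives $L_J=0$ for every $J\in P$. We have proved:

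$(*)$ *If $R_{jk}$ has a zero, then $j,k$ lie in a set $J$ with $L_J=0$, and $R_{il}$ has a zero for all distinct $i,l\in J$.*

Apply Proposition 5.4(1) to two active pairs. Whether they meet or are disjoint, we may scale and renumber so that $\{1,2\}$ is active and the vorticities are
$$(1,\ 1,\ 1,\ \theta,\ -1-\theta).$$
The function $R_{14}$ has a pole, and hence a zero. Let $J\supset\{1,4\}$ be given by $(*)$.

If $\theta\in\{1,-2\}$, the vorticities are a permutation of $(1,1,1,1,-2)$. Then $L_J\neq0$ for every $J$ with at least two elements, a contradiction.

Otherwise every active pair lies in $\{1,2,3\}$. So $R_{45}$ has no pole and is a nonzero constant. Thus $5\notin J$, and $L_J$ is one of $\theta$, $1+2\theta$ and $3+3\theta$. Since the vorticities are nonzero, $\theta=-\frac12$. This contradicts Proposition 5.4(3). ∎

**Proof of Theorem 1.1.** By Theorem 1.2 and Example 2.1, every central configuration other than Roberts' rhombi gives an isolated point of $\mathcal S_\kappa$.

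In (2.2), replace the two equations with $j=5$ by the linear equations $\sum\Gamma_jz_j=\sum\Gamma_jw_j=0$. This does not change the solutions. After clearing denominators, the other eight equations have degree five. Each isolated point of $\mathcal S_\kappa$ determines a different irreducible component of their common zero set, namely the closure of its orbit under $(z,w)\mapsto(az,a^{-1}w)$. By Bézout's inequality there are at most $5^8$ components. ∎

**Proof of Theorem 1.3.** We allow complex vorticities and use only Lemma 3.1 and Rules I, IV and V. By Chevalley's theorem on fiber dimensions, the set $\mathcal E\subset(\mathbb C^*)^N$ of vorticities with $\mathcal S_1$ infinite is constructible. Let $\mathcal A_N$ be its Zariski closure, and suppose that $\dim\mathcal A_N\ge N-1$. Then $\mathcal E$ contains a dense open subset of a hypersurface $q=0$, where $q$ is irreducible and is not a multiple of a coordinate.

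For each pair of partitions $P,Q$, consider the polynomial (3.1) and the minors of the matrix $M=(\Gamma_{A\cap B})_{A\in P,\,B\in Q}$. These are finitely many polynomials. Choose vorticities in $\mathcal E\cap\{q=0\}$ at which only those divisible by $q$ vanish, and choose a curve in $\mathcal S_1$.

Some $R_{jk}$ has both a pole and a zero. So there is a level $(P,Q)$ with $\chi_{jk}=1$, and a second level with $\chi'_{jk}=-1$. Let $F$ and $F'$ be their polynomials (3.1). They are nonzero, and by Rule IV they are divisible by $q$. They contain no squares of variables. Hence one of the following holds:

- $q$ is quadratic and proportional to $F$, and $F'=-F$;
- $q$ is linear, $F=q\ell$ and $F'=q\ell'$, where the linear forms $\ell,\ell'$ involve none of the variables of $q$.

In Steps 1 and 2 we work at the first level.

*Step 1: $q$ divides no nonzero minor of $M$.* The entries of $M$ with $A\cap B\ne\emptyset$ are independent linear forms. A factor of a nonzero minor is a polynomial in these entries, homogeneous of degree $0$ or $1$ in each row and in each column.

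If such a factor $q$ is linear, it is proportional to one entry $\Gamma_{A\cap B}$, with $|A\cap B|\ge2$. Then $F=q\ell$ has no monomial with both indices in $A\cap B$. But $\chi=-1$ on these pairs.

If $q$ is quadratic, then by irreducibility it is a combination of two products $M_{AB}M_{A'B'}$ and $M_{AB'}M_{A'B}$, both present. Their coefficients are opposite, because terms of a determinant that differ by a transposition have opposite signs. But all monomials of both products have coefficient $1$ in $F$.

This proves the step. Consequently, at the chosen vorticities, $M$ has the largest rank among all matrices that vanish wherever $A\cap B=\emptyset$.

*Step 2: $z_i$ and $w_i$ are never both large.* Suppose that they are, with $i\in A\cap B$. Take the coefficients of suitable negative powers of $t$ in Rule I and in its mirror version. This gives constant vectors $\xi,\eta$ with
$$M\eta=0,\qquad \xi^TM=0,\qquad \xi_A\eta_B\ne0.$$
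Add $1$ to the entry $M_{AB}$. Multiplying by $\xi^T$ shows that the kernel of the new matrix is $\{v\in\ker M:v_B=0\}$, which does not contain $\eta$. So the rank has increased, contrary to Step 1.

*Step 3: conclusion.* The sets $U=\{i:z_i\text{ is large}\}$ and $U'=\{i:w_i\text{ is large}\}$ of the first level are disjoint. It follows that $\chi_{il}=1$ exactly when one index lies in $U$ and the other in $U'$. Both sets are thus nonempty. Each has at least two elements, because $\sum\Gamma_iz_i=\sum\Gamma_iw_i=0$.

If $q$ is quadratic, then $\chi'=-\chi$. Both partitions of the second level join every element of $U$ to every element of $U'$. They therefore join the elements of $U$ to each other. This gives $\chi=1$ inside $U$, a contradiction.

If $q$ is linear, each pair in $U\times U'$ has exactly one index among the variables of $q$. By symmetry, assume that $q$ involves all of $U$ and none of $U'$. For $l\in U'$, the form $\sum_{i\neq l}\chi_{il}\Gamma_i$ is then a nonzero multiple of $q$. The value $\chi_{il}=-1$ can occur only for $i\in U'$, so $q$ is proportional to $\Gamma_U$.

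Now $F'=q\ell'$ has a coefficient equal to $-1$. Hence some index $l$ has $\chi'_{il}=-1$ for all $i\in U$. As before, this forces $\chi'=-1$ inside $U$. But $q\ell'$ has no monomial with both indices in $U$. This contradiction proves that $\dim\mathcal A_N\le N-2$. ∎
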